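\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{natbib}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newcommand{\PV}{\mathop{\rm P.V.}\nolimits}
\newcommand{\osc}{\mathop{\rm osc}\nolimits}
\newcommand{\sgn}{\mathop{\rm sgn}\nolimits}
\newcommand{\re}{\mathrm{e}}
\newcommand{\cL}{\mathcal{L}}
\providecommand{\abs}[1]{\lvert#1\rvert}
\providecommand{\norm}[1]{\lVert#1\rVert}
\providecommand{\avg}[1]{\langle#1\rangle}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}

\title[Blowup Rate of the Hou--Luo Model]{Universal Bounds on the Blowup Rate of the Hou--Luo Model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\section*{Abstract}
We ask how fast an arbitrary smooth periodic solution of the Hou--Luo model for the 3D Euler equations can become singular. We prove that the transported scalar is log-Lipschitz with constant $C\tau^{-2}$, where $\tau$ is the distance to the ends of the existence interval and $C$ is an absolute constant. This is the self-similar rate, and it holds with no assumption on the symmetry, sign or size of the data. It follows that every singularity either has exactly the self-similar exponent in the maximum norm, or has higher derivatives that reach the size $\exp((T-t)^{-\epsilon})$. In particular, no blowup governed by power laws is faster than self-similar. For all nondegenerate data with the symmetries and signs of the Luo--Hou scenario, we also bound the strain at the stagnation point by the self-similar rate times one logarithm.

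\section{Background}\label{sec_intro}
The computations of \citet{lh2014} showed a smooth axisymmetric Euler flow in a cylinder losing regularity at a ring of stagnation points on the wall. On the wall $r=1$ the radial velocity vanishes, and the angular velocity and vorticity obey
\begin{displaymath}
  (\partial_t+u^z\partial_z)(u^\theta)^2=0,\qquad (\partial_t+u^z\partial_z)\,\omega^\theta=\partial_z (u^\theta)^2 .
\end{displaymath}
\citet{hl2013} closed these two equations by a one-dimensional Biot--Savart law, and the resulting model has guided much of the later work on the 3D problem. That work led to the computer-assisted proof by \citet{ch2022} of a nearly self-similar singularity on the wall.

In a self-similar blowup at time $T$, the vorticity has size $(T-t)^{-1}$ and the gradient of $(u^\theta)^2$ has size $(T-t)^{-2}$. Stability arguments establish these rates for solutions close to a given profile, but they give no information about other solutions. For subcritical semilinear heat and wave equations there are bounds on the rate of general singularities \citep{gk1987,mz2003}, and in the parabolic case even universal bounds, which do not depend on the solution \citep{pqs2007}. We prove a bound of this kind for the 1D model, although it is time-reversible and has no smoothing and no known conserved energy.

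\section{The 1D Model and Its Universal Bound}\label{sec_model}
In the notation of \citet{hl2013}, the model is
\begin{subequations}\label{eqn_hl}
\begin{align}
  u_t+vu_z&=0,\\
  \omega_t+v\omega_z&=u_z,\\
  v_z=H\omega&:=\frac1L\PV\int_0^L\omega(y)\cot[\mu(z-y)]\,dy,\qquad \mu=\pi/L.
\end{align}
\end{subequations}
All functions are $L$-periodic in $z$, and $v$ has zero mean. The scalar $u$ stands for $(u^\theta)^2$ and is often denoted by $\theta$. By a solution we always mean a $C^\infty$ solution. The mean of $\omega$ and the oscillation $\osc u=\max u-\min u$ are conserved. Constants may be added to $u$ and to $\omega$, so we take $\omega$ to have zero mean. The model is invariant under the scalings and the reflection
\begin{equation}\label{eqn_sym}
  (u,\omega)\mapsto\Bigl(\frac{\alpha^2}{\beta}\,u,\ \alpha\omega\Bigr)(\beta z,\alpha t),\qquad (u,\omega)\mapsto(u,-\omega)(-z,t).
\end{equation}
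Smooth data generate a unique local solution, and if its maximal time $T$ is finite, then
\begin{equation}\label{eqn_bkm}
  \int_0^T\norm{v_z(t)}_{L^\infty}\,dt=\infty;
\end{equation}
see \citet[Theorems 2.1, 2.2 and 3.1]{hl2013} and \citet{chklsy2017}.

\citet{hl2013} derived blowup for a particular datum from a convexity property of $v$, which they checked numerically. \citet{chklsy2017} proved blowup for a class of data with the same symmetries and signs. Their proof is by contradiction and gives no rate. On the real line, \citet{chh2022} constructed a stable self-similar blowup with computer assistance, \citet{hqww2025} obtained a profile by a fixed-point argument, and \citet{hli2026} proved the finite-codimensional stability of that profile. These do not appear to be the only singularities: the simulations of \citet{chl2026} show degenerate data blowing up away from the stagnation point, with a nonsymmetric profile. Nor does scaling alone determine the rate in models of this type. The equation of \citet{clm1985} has two-scale singularities whose vorticity grows like a higher power of $(T-t)^{-1}$ \citep{hqw2024}.

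We know of no earlier upper bound on the blowup rate of general solutions of \eqref{eqn_hl}. Our main result is the following.

\begin{theorem}[Universal bound]\label{thm_main}
There is an absolute constant $C$ such that every solution of \eqref{eqn_hl} on a time interval $(t_0-\tau,t_0+\tau)$ satisfies
\begin{equation}\label{eqn_main}
  \abs{u(y,t_0)-u(z,t_0)}\leq\frac{C}{\tau^2}\,\abs{y-z}\,\log^5\frac{\re L}{\abs{y-z}},\qquad 0<\abs{y-z}\leq L.
\end{equation}
\end{theorem}

The right-hand side does not involve the solution. The estimate is invariant under \eqref{eqn_sym}, so no other power of $\tau$ is possible. We do not claim that the power of the logarithm is optimal. Already at the largest scale, \eqref{eqn_main} gives $\osc u\leq CL\tau^{-2}$. Hence the maximal time satisfies $T\leq C(L/\osc u_0)^{1/2}$, whatever $\omega_0$ is.

The proof follows the entropy of a probability measure carried by a front of $u$. Such an entropy was used by \citet{chklsy2017} for a model with a simplified Biot--Savart law, and they noted that their argument does not apply directly to \eqref{eqn_hl}. The second derivative of the entropy has a part that is quadratic in $\omega$ and a part that is linear in $u$. The quadratic part is nonnegative by an identity of \citet{bkp2016}, which was also used by \citet{pw2016} to prove blowup for the Wunsch equation. We identify this part with a Littlewood--Paley square function, so that it controls the vorticity carried by the front. The linear part has no sign. We bound its time integral by the vorticity generated on other fronts, at all scales. These two estimates combine into a sublinear inequality for a supremum over all fronts, and that inequality closes with no smallness assumption. The details are in Section \ref{sec_proof}.

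\section{The Blowup Rate of the 1D Model}\label{sec_rate}
In this section $u_0$ is nonconstant, $T<\infty$ is the maximal time, and
\begin{displaymath}
  \tau=T-t,\qquad \ell=\log(\re+1/\tau).
\end{displaymath}
For $t\geq T/2$, Theorem \ref{thm_main} applies at $t_0=t$ with this $\tau$. We measure the size of the solution and of its higher derivatives by
\begin{gather*}
  Z(t)=1+\norm{\omega(t)}_{L^\infty}+\norm{u_z(t)}_{L^\infty}^{1/2},\\
  \cL(t)=\log\Bigl(\re+\max_{0\leq s\leq t}\bigl\{\norm{\omega_z(s)}_{L^\infty}+\norm{u_{zz}(s)}_{L^\infty}\bigr\}\Bigr).
\end{gather*}

\begin{theorem}[Blowup rate]\label{thm_rate}
Let $0<\gamma<1$. There are constants $c,C>0$, depending on the solution and on $\gamma$, such that for $T/2\leq t<T$,
\begin{gather}
  \norm{u(t)}_{C^\gamma}\leq C\tau^{-2\gamma}\ell^{5\gamma},\label{eqn_holder}\\
  c\,\biggl[\int_t^T\cL(s)\,ds\biggr]^{-1}\leq Z(t)\leq C\tau^{-1}\cL(t)^5.\label{eqn_two}
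\end{gather}
Consequently, either
\begin{equation}\label{eqn_exp}
  Z(t)=(T-t)^{-1+o(1)}\qquad\text{as } t\to T,
\end{equation}
or there are $\epsilon>0$ and $t_n\to T$ with $\cL(t_n)\geq(T-t_n)^{-\epsilon}$.
\end{theorem}

In particular, if $\omega_z$ and $u_{zz}$ are bounded by any power of $1/\tau$, then
\begin{displaymath}
  c\,\tau^{-1}\ell^{-1}\leq Z(t)\leq C\tau^{-1}\ell^5.
\end{displaymath}
So the model has no singularity, with one collapsing scale or with several, in which these derivatives follow power laws and $Z$ grows with a non-self-similar exponent. We have not been able to exclude the second alternative, in which the derivatives reach $\exp(\tau^{-\epsilon})$. The bounds \eqref{eqn_main}, \eqref{eqn_holder} and \eqref{eqn_two} hold in both cases.

\begin{proof}
For \eqref{eqn_holder}, use the boundedness of $u$ when $\abs{y-z}\geq\tau^2\ell^{-5}$ and use \eqref{eqn_main} otherwise.

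Put $d=L\re^{-\cL(t)}$. Comparing $u_z$ with a difference quotient of step $d$, we obtain
\begin{displaymath}
  \norm{u_z}_{L^\infty}\leq C\tau^{-2}\log^5(\re L/d)+d\,\norm{u_{zz}}_{L^\infty}\leq C\tau^{-2}\cL^5.
\end{displaymath}
Since $\cL$ is nondecreasing, integration of the $\omega$-equation along characteristics gives $\norm{\omega}_{L^\infty}\leq C\tau^{-1}\cL^5$. This proves the upper bound in \eqref{eqn_two}.

The lower bound is trivial unless $\cL$ is integrable, so assume that it is. Splitting the integral for $H\omega$ at distance $d$ gives $\norm{v_z}_{L^\infty}\leq CZ\cL$. By \eqref{eqn_bkm}, $Z$ is unbounded. The function $Z$ is locally Lipschitz, and the equations for $\omega$ and $u_z$ along characteristics give
\begin{displaymath}
  Z'\leq\norm{u_z}_{L^\infty}+\tfrac12\norm{v_z}_{L^\infty}\norm{u_z}_{L^\infty}^{1/2}\leq C\cL Z^2.
\end{displaymath}
Integrating $(1/Z)'\geq-C\cL$ from $t$ to a sequence of times along which $Z\to\infty$ proves the lower bound. Finally, if the second alternative fails, then $\cL=\tau^{-o(1)}$, and \eqref{eqn_two} implies \eqref{eqn_exp}.
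\end{proof}

At the stagnation point of the Luo--Hou scenario, we obtain pointwise bounds with no assumption on higher derivatives. Consider the class of \citet{chklsy2017}:
\begin{equation}\label{eqn_class}
  u_0\text{ even},\quad\omega_0\text{ odd},\quad u_0(0)=0,\qquad u_0',\,\omega_0\geq0\ \text{ on }[0,\tfrac12L].
\end{equation}
It contains the datum $u_0=a\sin^2(\mu z)$, $\omega_0=0$ of \citet{hl2013}, whose argument sought a lower bound for the strain $-v_z(0,t)$. We bound this quantity from above.

\begin{theorem}[Rate at the stagnation point]\label{thm_stag}
Assume \eqref{eqn_class}. Then
\begin{equation}\label{eqn_stag_u}
  \mu\,u(z,t)\cot(\mu z)\leq\frac{22}{(T-t)^2},\qquad 0<z<\tfrac12L,\quad 0\leq t<T.
\end{equation}
If also $u_0''(0)>0$, then there is a constant $C$, depending on the data, such that
\begin{equation}\label{eqn_stag_v}
  0\leq-v_z(0,t)\leq\frac{C}{T-t}\log\Bigl(\re+\frac1{T-t}\Bigr),\qquad 0\leq t<T.
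\end{equation}
\end{theorem}

The first estimate comes from localizing the argument of \citet{chklsy2017}. The second also needs Theorem \ref{thm_main}. Both are proved in Section \ref{ssec_stag}.

\section{Proof of the Universal Bounds}\label{sec_proof}
We write $D=\partial_t+v\partial_z$ and $\Lambda=H\partial_z$, and we call a trajectory of $v$ on $\mathbb R$ a particle. In Sections \ref{ssec_sq}--\ref{ssec_main}, the period is $L=2\pi$, $\avg{\cdot}$ is the average over a period, and $A\lesssim B$ means $A\leq CB$ with $C$ absolute.

\subsection{A Square Function Inequality}\label{ssec_sq}
From \eqref{eqn_hl} we obtain
\begin{equation}\label{eqn_lag}
  D\omega=u_z,\qquad Du_z=-v_zu_z,\qquad D(-v_z)=q-\Lambda u,
\end{equation}
where
\begin{displaymath}
  q:=H(v\omega_z)-vH\omega_z.
\end{displaymath}
The positivity of $q$ is due to \citet{bkp2016}. We need a quantitative form of it.

\begin{lemma}\label{lmm_sq}
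Let $m\geq0$ be bounded and periodic with $\avg m=1$. Then $\avg{mq}\geq0$ and
\begin{displaymath}
  \avg{m\omega}^2\leq2\,\avg{m\log m}\,\avg{mq}.
\end{displaymath}
\end{lemma}

\begin{proof}
By approximation we may assume that $m$ is smooth and positive. Write $\omega=\sum_{k\neq0}b_k\re^{ikz}$. Then $v=-\sum_{k\ne0}\abs k^{-1}b_k\re^{ikz}$, and $H$ has symbol $-i\sgn k$. Hence
\begin{displaymath}
  q=\sum_{k,l\neq0}\frac{l}{\abs k}\bigl[\sgn l-\sgn(k+l)\bigr]b_kb_l\,\re^{i(k+l)z}
   =2\sum_{k,l\geq1}\frac{\min(k,l)}{\max(k,l)}\,b_k\bar b_l\,\re^{i(k-l)z},
\end{displaymath}
because only the terms with $kl<0$ and $\abs k\geq\abs l$ contribute to the first sum.

Let $\tilde\omega(z,y)$ and $\tilde m(z,y)$ be the bounded harmonic extensions to $y>0$. Then
\begin{gather*}
  \abs{\nabla\tilde\omega}^2=4\sum_{k,l\geq1}kl\,b_k\bar b_l\,\re^{i(k-l)z}\re^{-(k+l)y},\\
  \avg{\tilde m\,\re^{i(k-l)z}}=\re^{-\abs{k-l}y}\avg{m\,\re^{i(k-l)z}}.
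\end{gather*}
Since $k+l+\abs{k-l}=2\max(k,l)$, integration against $y\,dy$ gives
\begin{displaymath}
  \avg{mq}=2\int_0^\infty y\,\avg{\tilde m\abs{\nabla\tilde\omega}^2}\,dy\geq0.
\end{displaymath}
Thus $q$ is a multiple of the square of the classical $g^*$ function \citep{stein1970}. Green's formula, applied to $\tilde m\tilde\omega$ and $\tilde m\log\tilde m$, gives
\begin{displaymath}
  \avg{m\omega}=2\int_0^\infty y\,\avg{\nabla\tilde m\cdot\nabla\tilde\omega}\,dy,\qquad
  \avg{m\log m}=\int_0^\infty y\,\avg{\abs{\nabla\tilde m}^2/\tilde m}\,dy.
\end{displaymath}
The lemma follows from the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Basic Estimates}\label{ssec_est}
Let $(u,\omega)$ be a solution on the closed time interval $[-1,1]$, with $K:=\osc u>0$. A \emph{pair} consists of two particles $a(t)<b(t)$ on which $u$ takes different values. Its height and slope are
\begin{displaymath}
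  h=\abs{u(b(t),t)-u(a(t),t)},\qquad \sigma(t)=\frac{h}{b(t)-a(t)}.
\end{displaymath}

Suppose that the pair is increasing, that is, $\lambda_1:=u(a)<\lambda_2:=u(b)$. As $u$ need not be monotone between $a$ and $b$, we select one particle on each level, as in the rising sun lemma:
\begin{displaymath}
  z_\lambda(t)=\max\{z\in[a(t),b(t)]\colon u(z,t)\leq\lambda\},\qquad\lambda_1\leq\lambda<\lambda_2.
\end{displaymath}
The flow preserves order and the values of $u$, so each $z_\lambda$ is a particle. It increases strictly with $\lambda$, and
\begin{equation}\label{eqn_sun}
  u(z_\lambda)=\lambda,\qquad u>\lambda\ \text{ on }(z_\lambda,b].
\end{equation}
By periodicity, the set $\Gamma(t)$ of these points lies in $(b-2\pi,b)$. The gradient $p_\lambda=u_z(z_\lambda)$ is nonnegative, and by Sard's theorem it is positive for almost every $\lambda$.

Take the weight $w(\lambda)=6(\lambda-\lambda_1)(\lambda_2-\lambda)/h^3$ on $[\lambda_1,\lambda_2]$. It has integral one, with $w\leq3/(2h)$ and $\abs{w'}\leq6/h^2$. Let $m$ be the periodic extension of $2\pi w(u)u_z\mathbf 1_\Gamma$. This function is bounded, and the area formula gives
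\begin{displaymath}
  \avg{mg}=\int w(\lambda)g(z_\lambda)\,d\lambda
\end{displaymath}
for every continuous periodic $g$. Here and below, integrals in the levels without limits are over $[\lambda_1,\lambda_2]$. Define
\begin{gather*}
  P=\avg{mu_z},\qquad M=\avg{m\omega},\qquad Q=\avg{mq},\\
  E=\avg{m\log m}=\int w\log(2\pi wp_\lambda)\,d\lambda.
\end{gather*}
By \eqref{eqn_lag} and Lemma \ref{lmm_sq},
\begin{equation}\label{eqn_ode}
  M'=P\geq0,\qquad E''=Q-\avg{m\Lambda u},\qquad M^2\leq2EQ,\qquad E,\,Q\geq0.
\end{equation}
We apply Jensen's inequality twice. Since $\abs\Gamma\leq b-a$, we have $E\geq\log(2\pi/(b-a))$. Also $E\leq\log\int2\pi w^2p_\lambda\,d\lambda$. Therefore
\begin{equation}\label{eqn_jensen}
  2\pi\sigma\leq h\,\re^{E}\leq3\pi P.
\end{equation}

For a decreasing pair, we define $P$ by first applying the reflection in \eqref{eqn_sym}. The quantity to be estimated is
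\begin{displaymath}
  f(r)=\sup_{\text{pairs}}\ \frac1{N(h)^2}\int_{-r}^rP(t)\,dt,\qquad N(h)=\log\frac{\re(1+K)}{h}\geq1,
\end{displaymath}
for $0<r\leq1$. It is finite because $P\leq\norm{u_z}_{L^\infty}$. It is unchanged by reflection, so it will suffice to treat increasing pairs. By \eqref{eqn_jensen}, any two particles $x(t)$, $y(t)$ whose values of $u$ differ by $\delta>0$ satisfy
\begin{equation}\label{eqn_pair}
  \int_{-r}^r\frac{\delta}{\abs{x(t)-y(t)}}\,dt\leq\frac32\,f(r)N(\delta)^2.
\end{equation}

The next lemma bounds the term without a sign in \eqref{eqn_ode}.

\begin{lemma}\label{lmm_force}
For each increasing pair there is a function $F(t)\geq0$ such that
\begin{displaymath}
  E''\geq Q-F,\qquad\int_{-r}^rF\,dt\lesssim f(r)N(h)^3\quad\text{for } 0<r\leq1.
\end{displaymath}
\end{lemma}

\begin{proof}
As $\epsilon\to0$, $\Lambda u$ is the uniform limit of
\begin{displaymath}
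  \Lambda_\epsilon u(z)=\frac1\pi\int_{\mathbb R}\frac{u(z)-u(y)}{(z-y)^2+\epsilon^2}\,dy.
\end{displaymath}
Let $k(d)=\int_d^\infty(s^2+\epsilon^2)^{-1}ds$, which is bounded and at most $1/d$. At $z=z_\lambda$ we insert
\begin{displaymath}
  \lambda-u(y)=\int_{-\infty}^\lambda\mathbf 1_{\{u(y)\leq\nu\}}\,d\nu-\int_\lambda^\infty\mathbf 1_{\{u(y)>\nu\}}\,d\nu
\end{displaymath}
and estimate the contribution of each level $\nu$ to $\pi\Lambda_\epsilon u(z_\lambda)$, using \eqref{eqn_sun}.
\begin{enumerate}
\item If $\lambda_1\leq\nu<\lambda$, the set $\{u\leq\nu\}$ avoids $(z_\nu,b]$. The contribution is at most $k(z_\lambda-z_\nu)+k(b-z_\lambda)$.
\item If $\lambda<\nu<\lambda_2$, the set $\{u>\nu\}$ contains $(z_\nu,b]$. The contribution is at most $-k(z_\nu-z_\lambda)+k(b-z_\lambda)$.
\item If $\min u\leq\nu<\lambda_1$, let $y^\pm_{\lambda,\nu}$ be the nearest points on the two sides of $z_\lambda$ at which $u=\nu$. They are particles, and the contribution is at most $\sum_\pm\abs{z_\lambda-y^\pm_{\lambda,\nu}}^{-1}$.
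\item The remaining levels contribute at most zero.
\end{enumerate}
Now integrate against $w(\lambda)\,d\lambda$. The singular terms in (1) and (2) are antisymmetric in $\lambda$ and $\nu$, so they add up to
\begin{displaymath}
  \frac12\iint\bigl[w(\lambda)-w(\nu)\bigr]\sgn(\lambda-\nu)\,k(\abs{z_\lambda-z_\nu})\,d\nu\,d\lambda.
\end{displaymath}
We use $\abs{w'}\leq6/h^2$ and $hw(\lambda)\leq6(\lambda_2-\lambda)/h$, and let $\epsilon\to0$. This gives $\avg{m\Lambda u}\leq F$, where
\begin{multline*}
  \pi F=\frac3{h^2}\iint\frac{\abs{\lambda-\nu}}{\abs{z_\lambda-z_\nu}}\,d\nu\,d\lambda+\frac6h\int\frac{\lambda_2-\lambda}{b-z_\lambda}\,d\lambda\\
  +\sum_\pm\int w(\lambda)\int_{\min u}^{\lambda_1}\frac{d\nu}{\abs{z_\lambda-y^\pm_{\lambda,\nu}}}\,d\lambda.
\end{multline*}
Each denominator is the distance between two particles. Hence by \eqref{eqn_pair}, $\int_{-r}^rF\,dt$ is at most a constant times $f(r)$ times
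\begin{multline*}
  \frac1{h^2}\iint N(\abs{\lambda-\nu})^2\,d\nu\,d\lambda+\frac1h\int N(\lambda_2-\lambda)^2\,d\lambda\\
  +\int w(\lambda)\int_{\lambda-\lambda_1}^KN(\delta)^2\,\frac{d\delta}\delta\,d\lambda.
\end{multline*}
The last inner integral is at most $N(\lambda-\lambda_1)^3$. Since $N(sh)\leq N(h)\log(\re/s)$ for $0<s\leq1$, the whole expression is $\lesssim N(h)^3$.
\end{proof}

We can now bound the vorticity generated on every front.

\begin{prop}\label{prop_f}
There is an absolute constant $C$ such that $f(1/2)\leq C$.
\end{prop}

\begin{proof}
Let $1/2\leq r<R\leq1$, and put $d=R-r$ and $g=1+f(R)$. Fix an increasing pair, and write $N=N(h)$ and
\begin{displaymath}
  A=\int_{-r}^rP\,dt=M(r)-M(-r).
\end{displaymath}
Either $M(r)\geq A/2$ or $M(-r)\leq-A/2$. Since $M$ is nondecreasing, $\abs M\geq A/2$ throughout one of the intervals $[r,R]$ and $[-R,-r]$. Call that interval $J$.

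By \eqref{eqn_jensen}, Jensen's inequality in time, and $1/h\leq\re^N$,
\begin{displaymath}
  \int_JE\,dt\leq d\log\biggl[\frac{3\pi}{hd}\int_JP\,dt\biggr]\leq d\log\frac{3\pi gN^2\re^N}{d}\lesssim g^{1/2}N.
\end{displaymath}
Choose a smooth $\chi$ supported in the interior of $J$, with $0\leq\chi\leq1$, $\int\chi\geq d/2$ and $\abs{\chi''}\lesssim d^{-2}$. Lemma \ref{lmm_force} and $E\geq0$ give
\begin{displaymath}
  \int\chi Q\,dt\leq\int\chi''E\,dt+\int\chi F\,dt\lesssim d^{-2}g^{1/2}N+gN^3\lesssim d^{-2}gN^3.
\end{displaymath}
By \eqref{eqn_ode} and the Cauchy--Schwarz inequality,
\begin{displaymath}
  \Bigl(\frac{Ad}4\Bigr)^2\leq\biggl(\int\chi\abs M\,dt\biggr)^2\leq2\int\chi E\,dt\int\chi Q\,dt\lesssim d^{-2}g^{3/2}N^4.
\end{displaymath}
Thus $A/N^2\lesssim d^{-2}g^{3/4}$. Taking the supremum over all pairs, we find
\begin{displaymath}
  1+f(r)\leq C_1(R-r)^{-2}\bigl[1+f(R)\bigr]^{3/4}
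\end{displaymath}
with $C_1\geq1$ absolute. Iterating this along $r_j=1-2^{-j-1}$, $j\geq0$, yields
\begin{displaymath}
  \log\bigl[1+f(1/2)\bigr]\leq\sum_{j=0}^{n-1}\Bigl(\frac34\Bigr)^j\log\bigl(4^{j+2}C_1\bigr)+\Bigl(\frac34\Bigr)^n\log\bigl[1+f(1)\bigr].
\end{displaymath}
Since $f(1)$ is finite, the last term vanishes as $n\to\infty$.
\end{proof}

\subsection{Proof of Theorem \ref{thm_main}}\label{ssec_main}
It suffices to prove \eqref{eqn_main} with any smaller $\tau$. By \eqref{eqn_sym}, we may therefore assume that $L=2\pi$, $t_0=0$, $\tau=1$, and that the solution is smooth on $[-1,1]$ with $K>0$.

Fix a pair, which we may take to be increasing, and write $N=N(h)$. By Lemma \ref{lmm_force} and Proposition \ref{prop_f},
\begin{displaymath}
  E''\geq-F,\qquad\int_{-1/2}^{1/2}F\,dt\leq C_2N^3,\qquad\int_{-1/2}^{1/2}P\,dt\lesssim N^2,
\end{displaymath}
with $C_2\geq2$ absolute. Let $s=(C_2N^3)^{-1}$. If $E'(0)\geq0$, then $E'\geq-1/s$ on $[0,1/2]$, so $E\geq E(0)-1$ on $[0,s]$. If $E'(0)<0$, the same bound holds on $[-s,0]$. By \eqref{eqn_jensen}, $P\gtrsim h\re^{E(0)}\gtrsim\sigma(0)$ on an interval of length $s$. Hence $s\,\sigma(0)\lesssim N^2$, that is,
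\begin{equation}\label{eqn_almost}
  h\lesssim\bigl[b(0)-a(0)\bigr]N(h)^5.
\end{equation}

It remains to remove $K$ from $N$. Apply \eqref{eqn_almost} to a minimum and a maximum of $u$ within one period. This gives $K\lesssim N(K)^5$. If $K\geq1$, then $N(K)\leq\log(2\re)$, so in all cases $K\lesssim1$. Now consider any pair with $d=b(0)-a(0)\leq2\pi$. If $h\leq d$, then \eqref{eqn_main} is clear. If $h>d$, then $N(h)\leq\log(\re(1+K)/d)\lesssim\log(2\pi\re/d)$, and \eqref{eqn_almost} gives \eqref{eqn_main}. \qed

\subsection{Proof of Theorem \ref{thm_stag}}\label{ssec_stag}
By scaling we take $L=\pi$. The conditions \eqref{eqn_class} are preserved by the flow. For $0<z<\pi/2$, the Biot--Savart law reads
\begin{equation}\label{eqn_bs}
  -v(z)\cot z=\frac1\pi\int_0^{\pi/2}\omega(y)\cot y\ \kappa\Bigl(\frac{\tan z}{\tan y}\Bigr)\,dy,\qquad\kappa(s)=\frac1s\log\Bigl|\frac{s+1}{s-1}\Bigr|.
\end{equation}
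Here $\kappa>0$, and $\kappa\geq2$ on $(0,1)$. Set
\begin{displaymath}
  \Omega(z,t)=\frac2\pi\int_z^{\pi/2}\omega(y,t)\cot y\,dy,
\end{displaymath}
so that $-v_z(0,t)=\Omega(0,t)\geq0$. We use the following result of \citet[Section 4]{chklsy2017}: if $\omega$ is smooth, odd, $\pi$-periodic and nonnegative on $[0,\pi/2]$, then
\begin{displaymath}
  \int_z^{\pi/2}\omega\,(v\cot y)_y\,dy\geq0,\qquad 0\leq z\leq\pi/2.
\end{displaymath}
Together with \eqref{eqn_bs} and an integration by parts, it gives
\begin{equation}\label{eqn_mono}
  D\log\cot z\geq\Omega\geq0,\qquad D\Omega\geq\frac2\pi\int_z^{\pi/2}u_y\cot y\,dy\geq0.
\end{equation}

\emph{Step 1: proof of \eqref{eqn_stag_u}.} Fix $(z_0,t_0)$ with $h=u(z_0,t_0)>0$. For $0<s<1$, let $x_s(t)$ be the leftmost particle in $(0,\pi/2)$ on which $u=sh$. Put
\begin{displaymath}
  I(t)=\int_0^1\log\frac{\cot x_s}{\cot z_0}\,ds,\qquad I_0(t)=\int_{t_0}^t\int_0^1\Omega(x_s(t'),t')\,ds\,dt'.
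\end{displaymath}
The integral $I$ is finite because $u=O(z^2)$, and $I(t_0)\geq0$. By \eqref{eqn_mono}, $I\geq I_0$ on $[t_0,T)$. The second inequality in \eqref{eqn_mono} and Jensen's inequality give
\begin{displaymath}
  I_0''\geq\frac{2h}\pi\int_0^1s\cot x_s\,ds\geq k\,\re^{I}\geq k\,\re^{I_0},\qquad k=\frac{2h\cot z_0}{\pi\re}.
\end{displaymath}
As $I_0(t_0)=0$ and $I_0'\geq0$, we get $(I_0')^2\geq2k(\re^{I_0}-1)$. Hence
\begin{displaymath}
  T-t_0\leq\int_0^\infty\frac{dx}{\sqrt{2k(\re^x-1)}}=\frac\pi{\sqrt{2k}}.
\end{displaymath}
This proves \eqref{eqn_stag_u}, since $\pi^3\re/4<22$.

Now follow the particle through $(z,t)$ up to time $t+\tau/2$. Along it, $u$ is constant and $\Omega$ is nondecreasing. So \eqref{eqn_mono} and \eqref{eqn_stag_u} imply
\begin{equation}\label{eqn_outer}
  \Omega(z,t)\leq\frac2\tau\log\frac{88}{\tau^2u(z,t)\cot z}.
\end{equation}

\emph{Step 2: the vorticity near the origin.} From now on $u_0''(0)>0$, and implicit constants may depend on the data. It suffices to consider $t\geq T/2$. Let $z_1(t)\leq\pi/4$ be the particle starting at $\pi/4$, and let $h_1=u_0(\pi/4)>0$. The function $\Psi(z,t)=\int_0^z\omega\,dy$ satisfies
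\begin{displaymath}
  D\Psi=u+\frac1\pi\int_0^z\PV\int_0^{\pi/2}\omega(x)\omega(y)\bigl[\cot(x-y)-\cot(x+y)\bigr]\,dy\,dx.
\end{displaymath}
For $y>z$ the bracket is negative. For $y<z\leq\pi/4$, the term $\cot(x-y)$ cancels by antisymmetry and $\cot(x+y)\geq0$. Thus $D\Psi\leq u$ on $[0,z_1]$. Initially $\Psi\lesssim u$ there, by nondegeneracy, so this bound persists up to time $T$.

Define
\begin{displaymath}
  G(t)=\re+h_1^{-1/2}+\int_0^{z_1}z^{-3/2}u_z\,dz,\qquad n=\log G\geq1,\qquad y_0=G^{-2}.
\end{displaymath}
Since $G\geq h_1z_1^{-3/2}$ and $G\geq h_1^{-1/2}$, we have $y_0\leq z_1$. Moreover,
\begin{equation}\label{eqn_mass}
  \Psi(y)\lesssim u(y)\leq Gy^{3/2},\qquad0\leq y\leq z_1.
\end{equation}
Let $z_*$ be the first point of $(0,z_1]$ at which $u(z)=z$, or $z_*=z_1$ if there is none. Then $u(z_*)\cot z_*\geq\min(\pi/4,h_1)$, and \eqref{eqn_outer} gives $\Omega(z_*)\lesssim\ell/\tau$. On $(0,z_*]$ we have $\Psi(y)\lesssim\min(y,Gy^{3/2})$, whence
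\begin{displaymath}
  \int_0^{z_*}\frac\omega y\,dy=\frac{\Psi(z_*)}{z_*}+\int_0^{z_*}\frac\Psi{y^2}\,dy\lesssim n.
\end{displaymath}
Therefore
\begin{equation}\label{eqn_strain}
  \Omega(0,t)\lesssim\ell/\tau+n.
\end{equation}

\emph{Step 3: the growth of $n$.} The measure $u_z\,dz$ is transported, so
\begin{displaymath}
  G'=\frac32\int_0^{z_1}\frac{-v}z\,z^{-3/2}u_z\,dz.
\end{displaymath}
For $z\leq\pi/4$, the factor $\kappa$ in \eqref{eqn_bs} is bounded unless $\abs{y-z}<z/2$. In that range it is $\lesssim1+\log_+(y/\abs{z-y})$. Hence
\begin{gather*}
  G'\lesssim G\,\Omega(0,t)+\int_0^{\pi/2}\omega(y)\cot y\ U(y)\,dy,\\
  U(y)=\int_{\{z<z_1,\ \abs{y-z}<z/2\}}\log_+\frac y{\abs{z-y}}\ z^{-3/2}u_z\,dz.
\end{gather*}
For $0<\delta<1$, we bound the logarithm by $\log(1/\delta)+\log_+(\delta y/\abs{z-y})$. By Theorem \ref{thm_main}, the measure $u_z\,dz$ on $(0,z_1)$ gives mass $\lesssim\tau^{-2}r\log^5(\re\pi/r)$ to the interval $(y-r,y+r)$. It follows that
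\begin{align*}
  U(y)&\lesssim G\log\frac1\delta+y^{-3/2}\tau^{-2}\int_0^{\delta y}\log^5\frac{\re\pi}r\,dr\\
  &\lesssim G\log\frac1\delta+\tau^{-2}\delta^{1/2}y^{-1/2}\log^5\frac{\re\pi}y.
\end{align*}
Note that $y^{-1/2}\log^5(\re\pi/y)\lesssim Gn^5\max(1,y_0/y)$. We choose
\begin{displaymath}
  \delta^{-1/2}=(\re+1/\tau)^2\,n^5\max(1,y_0/y),
\end{displaymath}
and obtain $U(y)\lesssim G\,[\ell+\log n+\log_+(y_0/y)]$. By \eqref{eqn_mass} and an integration by parts,
\begin{displaymath}
  \int_0^{y_0}\frac{\omega}y\log\frac{y_0}y\,dy\lesssim Gy_0^{1/2}=1.
\end{displaymath}
Combining these bounds with \eqref{eqn_strain}, we arrive at
\begin{displaymath}
  n'\lesssim(\ell+\log n)(n+\ell/\tau).
\end{displaymath}

Finally, put $R=\tau^{1/2}n$. Whenever $R\geq\re$, we have $\ell+\log n\lesssim\ell\log R$ and $1+\ell/(\tau n)\lesssim\ell\tau^{-1/2}$. Since $(\log R)'\leq n'/n$, this gives
\begin{displaymath}
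  (\log\log R)'\lesssim\ell^2\tau^{-1/2}.
\end{displaymath}
The right-hand side is integrable on $[T/2,T)$, so $R$ is bounded and $n\lesssim\tau^{-1/2}$. Inserting this in \eqref{eqn_strain} proves \eqref{eqn_stag_v}. \qed

\end{document}
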